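# Continua of capillary–gravity waves reach stagnation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Walsh proved that a continuum of periodic stratified capillary–gravity waves returns to a laminar flow, has unbounded velocity, or approaches stagnation. We remove the second alternative for all data. We remove the first for constant density and arbitrary vorticity, and for arbitrary stable stratification when the surface tension or the mode number is large. In the irrotational case every bifurcating continuum continues to overhanging waves. A key step is a proof that Crapper's waves are unique, with no positivity or periodicity assumption.

## 1. Introduction

### The problem

Fix $g,\sigma,L,m>0$ and $\alpha\in(0,1)$. Fix a Bernoulli function $\beta\in C^{1,\alpha}[0,m]$ and a positive nonincreasing density function $\rho\in C^{2,\alpha}[-m,0]$. Put
$$\rho_0=\rho(0),\qquad f(\psi,y)=gy\rho'(-\psi)-\beta(\psi).$$
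A *wave* consists of numbers $\mu,d$ and $C^{3,\alpha}$ functions $\eta>-d$ and $\psi$, even and $L$-periodic in $x$, with $\eta$ of mean zero. With $\Omega=\{-d<y<\eta(x)\}$ and $\Gamma=\{y=\eta(x)\}$, we require $\psi_y<0$ in $\overline\Omega$ and
$$\Delta\psi=f(\psi,y)\ \text{ in }\Omega,\qquad \psi=m\ \text{ on }y=-d,\qquad \psi=0\ \text{ on }\Gamma, \tag{1.1}$$
$$q^2+2g\rho_0y-2\sigma\kappa=\mu\quad\text{on }\Gamma. \tag{1.2}$$
Here $q=|\nabla\psi|$ and $\kappa=\eta''/(1+\eta'^2)^{3/2}$. This is the problem of Walsh [16], in whose notation $p_0=-m$, $Q=\mu+2g\rho_0d$ and $\sqrt\rho\,(c-u)=-\psi_y$.

The height $h(x,p)$ of the streamline $\psi=-p$ above the bed determines the wave. We give the pairs $(\mu,h)$ the topology of $\mathbb R\times C^{2,\alpha}$. A wave is *laminar* if $h_x\equiv0$.

Let $\mathcal N$ be the closure, in the set of waves, of the nonlaminar ones. A *continuum* is a connected component of $\mathcal N$. It is *bifurcating* if it contains a laminar flow. It *reaches stagnation* if the infimum of $\min(c-u)$ over it is zero.

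### Previous results

For constant density and $\sigma=0$, Constantin and Strauss [4] used a nodal property to exclude a return to laminar flow. Their maximum principle argument fails for $\sigma>0$.

Assuming a local bifurcation condition and a simple eigenvalue, Walsh [16, Theorem 1.1] obtained a continuum for which at least one of the following holds:

* (W1) it contains a second laminar flow;
* (W2) it reaches stagnation;
* (W3) $\min u\to-\infty$ along a sequence in it.

Later global theorems admit interior stagnation points or overhanging profiles; see Henry and Matioc [7], Ambrose, Strauss and Wright [2], and Wahlén and Weber [15]. These also end in lists of alternatives. Closed loops and unbounded speed remain alternatives in the recent three-dimensional theory [8]. I know of no earlier result that decides between (W1)–(W3) for $g,\sigma>0$.

Overhanging irrotational waves are known explicitly for $g=0$ [5, 10], and by perturbation for small gravity [1]. Okamoto [12] proved that Crapper's waves are unique among periodic solutions satisfying a positivity condition.

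### New results

Call a laminar flow *fast* if
$$\min q^3>gm^2\|\rho'\|_\infty .$$
For constant density all laminar flows are fast. All the flows in Walsh's family are fast too, since they satisfy $q^2>\epsilon_0$, where his $\epsilon_0$ obeys $\epsilon_0^{3/2}\ge2gm^2\|\rho'\|_\infty$.

Section 5 shows that for each $n\ge1$ at most one fast flow supports a linear wave of wavenumber $k_n=2\pi n/L$. This flow exists for all large $n$, and it lies in $\mathcal N$ whenever it exists. We write $\lambda_n$ for its value of $\mu$ and $\mathcal C_n$ for its continuum. Walsh's continuum is $\mathcal C_1$.

**Theorem 1.**

**(a)** *On any connected subset of $\mathcal N$ on which $\max h$ is bounded, $\mu$, the velocity and the curvature are bounded. Every continuum is path-connected, and is compact unless it reaches stagnation.*

**(b)** *A compact bifurcating continuum contains a laminar flow that is not fast. Hence every bifurcating continuum $\mathcal C$ satisfies*
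$$\inf_{\mathcal C}\ \min\sqrt\rho\,(c-u)\le\big(gm^2\|\rho'\|_\infty\big)^{1/3}.$$

**(c)** *Every bifurcating continuum reaches stagnation if $\rho$ is constant. The same holds if $-\beta(\psi)$ and $-\rho'(-\psi)$ are nondecreasing convex functions of $\psi$.*

**(d)** *For arbitrary $\beta,\rho$ there is $\sigma_0$ such that, for $\sigma\ge\sigma_0$ and every $n\ge1$, $\mathcal C_n$ exists and reaches stagnation.*

**(e)** *For arbitrary $\beta,\rho,\sigma$ and all large $n$, $\mathcal C_n$ contains exactly one laminar flow, has bounded velocity and curvature, and reaches stagnation.*

Thus (W3) can always be deleted from Walsh's list, and (W1) reduces to a return outside his laminar family. In cases (c)–(e), (W2) holds. Double eigenvalues of every resonance are covered, with no nondegeneracy condition. Part (c) includes linear and exponential $\rho$ of any strength when $\beta$ is constant.

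**Theorem 2.** *Let $\beta=0$ and let $\rho$ be constant. For all $g,\sigma,L,m>0$ and $n\ge1$, the continuum $\mathcal C_n$ exists. On it the depth, velocity and curvature are bounded, and the slope $|\eta'|$ is unbounded. In the conformal formulation of Section 7, the continuum through the same laminar flow contains overhanging waves without self-intersections.*

**Theorem 3.** *Let $F=\tau+i\theta$ be bounded and holomorphic in the upper half-plane and continuous up to the real axis. Suppose that $\theta_x=\sinh\tau$ on that axis. Then, for some $\theta_0,x_0\in\mathbb R$ and $r\in[0,1)$,*
$$F(z)=i\theta_0+2\log\frac{1+re^{ik(z-x_0)}}{1-re^{ik(z-x_0)}},\qquad k=\frac{1+r^2}{1-r^2}.$$

This is the equation for pure capillary waves on deep water. The solutions listed are Crapper's waves, rotated by $\theta_0$.

Outside (c)–(e), I do not exclude a compact continuum through a laminar flow that is not fast. The results concern whole continua: a continuum that reaches stagnation may also contain loops.

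The main idea is that a nodal property does hold when $\mu$ is large. There the number of inflection points is locally constant and comparable to $\mu$, which bounds $\mu$ on connected sets. Compactness is then excluded by a symmetry argument.

## 2. Proof of Theorem 3

The proof was suggested by the observation that $\cosh\tau+i\tau_x$ solves a complex Benjamin–Ono equation, and by the uniqueness arguments of Amick and Toland [3] and Toland [14].

Boundary Schauder estimates, the Cauchy–Riemann equations and the boundary condition show inductively that all derivatives of $F$ are bounded. Put $T=\theta_y=\tau_x$. Let $U\ge2$ be the bounded harmonic function with boundary values $1+\cosh\tau$.

The bounded holomorphic functions $U_y+iU_x$ and $\frac12(F')^2$ have the same imaginary part on the axis, and both tend to zero as $y\to\infty$. They therefore coincide, so
$$U_x=\theta_x\theta_y,\qquad U_y=\tfrac12(\theta_y^2-\theta_x^2),\qquad \nabla U\cdot\nabla\theta=\tfrac12T|\nabla\theta|^2. \tag{2.1}$$
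Define
$$\gamma=\arctan(T/U),\qquad \omega=\gamma+\theta/2,\qquad P=U^2+T^2=U^2\sec^2\gamma .$$
We show that $\omega$ is constant.

On the axis, $T_y=-\theta_{xx}=-(U-1)T$ and $U_y=\frac12(T^2-U^2+2U)$. Hence $\gamma_y=(UT_y-TU_y)/P=-T/2$ there, that is, $\omega_y=0$.

In the interior, $\operatorname{div}(P\nabla\gamma)=\operatorname{div}(U\nabla T-T\nabla U)=0$. By (2.1),
$$\operatorname{div}(P\nabla\omega)=\tfrac12\nabla P\cdot\nabla\theta
=P\Big(\frac{\nabla U}{U}+\tan\gamma\,\nabla\gamma\Big)\cdot\nabla\theta
=P\tan\gamma\ \nabla\omega\cdot\nabla\theta .$$
Substitute $\nabla\theta=2\nabla\omega-2\nabla\gamma$ and put $a=P\sec^2\gamma$. This gives
$$\operatorname{div}(a\nabla\omega)=2a\tan\gamma\,|\nabla\omega|^2 .$$
The weight $a$ is bounded above and below. For $K>2\sup|\tan\gamma|$, the bounded function $v=e^{K\omega}$ satisfies $\operatorname{div}(a\nabla v)\ge0$, with $v_y=0$ on the axis. Testing with $v\chi^2$ gives
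$$\int a\chi^2|\nabla v|^2\le4\int av^2|\nabla\chi|^2 .$$
Logarithmic cutoffs $\chi\uparrow1$ make the right side tend to zero. Thus $\omega$ is constant.

After subtracting a constant from $\theta$, we have $\omega=0$. So $|\theta|<\pi$, and on the axis
$$\theta_x=\sinh\tau,\qquad \tau_x=-(1+\cosh\tau)\tan(\theta/2).$$
These equations imply that $k=\cosh(\tau/2)/\cos(\theta/2)$ is constant on the axis and that $F'=2ik\sinh(F/2)$ there. The last identity extends to the half-plane and integrates to $\tanh(F/4)=re^{ik(z-x_0)}$. Finally, on the axis, $r^2=|\tanh(F/4)|^2=(k-1)/(k+1)$. ∎

## 3. Velocity bounds

In Sections 3 and 4 we allow vertical tangents. A *flow* is a periodic $C^{3,\alpha}$ solution of (1.1)–(1.2) with $q>0$ and $\psi_y\le0$ in $\overline\Omega$, whose surface satisfies $\int y\,dx=0$ over a period. Write
$$(-\psi_y,\psi_x)=q(\cos\theta,\sin\theta),\qquad|\theta|\le\pi/2 .$$
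On $\Gamma$, $\theta$ is the tangent angle and $\kappa=\theta_s$, where $s$ is arclength.

We consider flows of height $\max_\Gamma(y+d)\le M$, where $M<\infty$ unless $f\equiv0$. Constants $C$, and those implicit in $\asymp$, depend only on $M$ and the data. Hölder norms are taken uniformly over discs of a fixed radius.

Put $A=\max q$. Evaluating (1.2) at the highest and lowest points of $\Gamma$ gives
$$0\le2g\rho_0\max_\Gamma y\le\mu\le A^2. \tag{3.1}$$

To *rescale with speed $V$* is to measure velocities in units of $V$ and lengths in units of $\sigma/V^2$. In (1.2) this replaces $\sigma,\mu,g$ by $1,\mu/V^2,g\sigma/V^4$. It replaces $m$ and $L$ by $mV/\sigma$ and $LV^2/\sigma$, and $f$ by $\sigma V^{-3}f(\sigma\psi/V,\sigma y/V^2)$.

**Lemma 4.** *Consider flows, possibly rescaled, with $q,|\kappa|,|f|$ bounded and the distance from $\Gamma$ to the bed bounded below. In discs of a fixed radius centred on $\Gamma$, the surface is a single graph over its tangent line. Moreover $\nabla\psi$ is bounded in $C^\alpha$.*

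*If $\|f\|_{C^{1,\alpha}}$, $g$ and $1/\sigma$ are also bounded, then $\kappa$ is bounded in $C^{1,\alpha}$ and $\nabla\psi$ in $C^{2,\alpha}$.*

*Proof.* Let $|\kappa|\le K$ and take an arc of length at least $1/(4K)$. If $|\theta|\le\pi/3$ somewhere on it, then $\cos\theta\ge1/4$ on a subarc of length $1/(4K)$. Since $x$ is monotone, the endpoints are at least $1/(16K)$ apart. Otherwise $\sin\theta$ has one sign and $|\sin\theta|\ge\sqrt3/2$, with the same conclusion. This proves the first claim.

The $C^{1,\alpha}$ estimate for the Dirichlet problem gives the second. For the rest, alternate between (1.2) and Schauder estimates. ∎

**Lemma 5.** *In $\Omega$ we have $\min_\Gamma q-C\le q\le\max_\Gamma q+C$, with $C$ independent of $\sigma$. On $\Gamma$ we have $|y|\le C\log(2+A)$.*

*Proof.* If $f\equiv0$, put $\chi=0$. Otherwise solve $\Delta\chi=f\mathbf 1_\Omega$ periodically in the strip $-d<y<M-d$, with zero boundary values. Then $|\nabla\chi|\le C$. For a suitable constant $C_0$, the function
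$$W=C_0-(\psi-\chi)_y-i(\psi-\chi)_x$$
is holomorphic in $\Omega$, real on the bed, and satisfies $\operatorname{Re}W\ge1$. Reflect it across the bed and apply the maximum principle to $W$ and $1/W$. This proves the first claim.

The second claim is clear if $M<\infty$, so let $f\equiv0$. Let $y_0=\min_\Gamma y$ and $T=\max_\Gamma y-y_0$, and assume $T>8$.

Extended by zero above $\Gamma$, $\psi$ is subharmonic with Laplacian $q\,ds$. It vanishes on the vertical rays above the lowest points of $\Gamma$. Comparison in a half-strip gives $\psi\le Ce^{-\pi(y-y_0)/L}$ for $y\ge y_0$. Testing $\Delta\psi$ with a cutoff, we find $\int q\,ds\le Ce^{-\pi T/(2L)}$ on a unit arc starting at height $y_0+T/2$.

Integrating (1.2) over this arc and using (3.1),
$$g\rho_0(T-2)-2\pi\sigma\le\int q^2ds\le CAe^{-\pi T/(2L)}.$$
Hence $T\le C\log(2+A)$. ∎

**Proposition 6.** *If $A$ is large enough, then $\mu\asymp A^2$ and $q\asymp A$ throughout $\Omega$. In particular, $A^2\le C(1+\mu)$ for all flows.*

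*Proof.* Take a sequence of flows with $A\to\infty$ and a base point on each surface $\Gamma_j$. Move the base point to the origin and rescale with speed $A$. Then $q\le1$, $f\to0$ in $C^{1,\alpha}$, and the distance from $\Gamma_j$ to the bed is at least $mA/\sigma$.

Along a subsequence, $\mu/A^2\to\mu_\infty\in[0,1]$. By Lemma 5, $2\kappa=q^2-\mu_\infty+o(1)$ uniformly on $\Gamma_j$.

By Lemma 4, a further subsequence of the arclength parametrizations converges locally to a curve $\Gamma_\infty$, defined for all $s\in\mathbb R$. The stream functions converge in a collar on its fluid side to a harmonic function $\psi\ge0$. On $\Gamma_\infty$,
$$\psi=0,\qquad2\theta_s=q^2-\mu_\infty,\qquad|\theta|\le\pi/2 .$$
By Hopf's lemma, either $q\equiv0$ or $q>0$ on $\Gamma_\infty$.

*Step 1: $\mu_\infty>0$.* Choose base points that maximize $q$ on $\Gamma_j$. By Lemma 5, $q(0)=1$ in the limit. Suppose $\mu_\infty=0$. Then $\theta$ is strictly increasing on $\Gamma_\infty$, and $\int q^2ds\le2\pi$.

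We check that no other part of $\Gamma_j$ survives in the limit. Given $R$, there is $S>0$ such that, at $s=S$ on $\Gamma_\infty$, either $x>R$, or $y>R$ and $\theta>0$. On $\Gamma_j$, $x$ is nondecreasing and $d(\sin\theta)=\kappa\,dx\ge-o(1)\,dx$. So for large $j$ the part $s\ge S$ of $\Gamma_j$ avoids $[-R,R]^2$. The same argument applies to negative $s$.

Thus $\Gamma_\infty$ is a simple curve tending to infinity at both ends. The limit $\psi$ is positive and harmonic, with $q\le1$, on the whole domain on its fluid side.

Map that domain conformally onto the lower half-plane, fixing $\infty$. A positive harmonic function in a half-plane that vanishes on the boundary is linear. We may therefore normalize the map $\zeta$ so that $\operatorname{Im}\zeta=-\psi$.

Regard $W=d\zeta/dz=qe^{-i\theta}$ as a function of $\zeta$. It is bounded and holomorphic, and $\int_{\mathbb R}|W|\,d\zeta=\int q^2ds<\infty$. Cauchy's theorem gives $\int_{\mathbb R}W(1+it\zeta)^{-2}d\zeta=0$ for $t>0$. Letting $t\to0$ and taking real parts gives $\int q^2\cos\theta\,ds=0$. This is impossible, since $q>0$ and $|\theta|<\pi/2$.

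*Step 2.* Now choose base points that minimize $q$ on $\Gamma_j$. If $q(0)=0$ in the limit, then $\theta_s\equiv-\mu_\infty/2\ne0$, contradicting $|\theta|\le\pi/2$.

Since the sequence was arbitrary, $\mu\asymp A^2$ and $\min_\Gamma q\asymp A$ for large $A$. Lemma 5 extends the lower bound to $\Omega$. ∎

## 4. Counting inflection points

**Proposition 7.** *If $\mu$ is large enough, the curvature of a nonlaminar flow has only simple zeros. Their number $N$ per period satisfies $N\asymp\mu$.*

*Proof.* Rescale with speed $\sqrt\mu$, and put $D=m\sqrt\mu/\sigma$. The period is now $\asymp D^2$. By (3.1) and Proposition 6,
$$q\asymp1,\qquad0\le\psi\le D,\qquad\|f\|_{C^{1,\alpha}}\le CD^{-3},\qquad\|f_y\|_{C^{1,\alpha}}\le CD^{-5}.$$
On $\Gamma$,
$$2\theta_s=q^2-b^2,\qquad b=\sqrt{1-Gy},\qquad G=O(D^{-4}). \tag{4.1}$$

The gradient lines of $\psi$ foliate $\Omega$ and join $\Gamma$ to the bed. Following them shows that $\psi\asymp\operatorname{dist}(\cdot,\Gamma)$ and that the height is $O(D)$. In particular $b=1+O(D^{-3})$, and Lemma 4 applies.

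By the divergence theorem, the values of $\int q\,ds$ over one period of any two streamlines differ by $O(1)$. So every streamline has length $\asymp D^2$ per period.

Put $\varepsilon=\max|\nabla\theta|$. Then $0<\varepsilon\le C$. Since $\varepsilon$ may be arbitrarily small, we must estimate everything relative to it.

*Step 1: equations for $\theta$.* Let the subscripts $s$ and $\nu$ denote derivatives along $\mathbf t=(\cos\theta,\sin\theta)$ and $\boldsymbol\nu=(-\sin\theta,\cos\theta)$. The equations $\operatorname{div}(q\mathbf t)=0$ and $\Delta\psi=f$ read
$$q_s=-q\theta_\nu,\qquad q_\nu=q\theta_s-f. \tag{4.2}$$
Also $\operatorname{div}(q^2\nabla\theta)=\psi_x\Delta\psi_y-\psi_y\Delta\psi_x=f_yq\sin\theta$; compare [6]. Combining this with (4.2), and differentiating (4.1), we obtain
$$\Delta\theta=\frac{2f\theta_\nu+f_y\sin\theta}{q}\ \text{ in }\Omega,\qquad
\theta_{ss}+q^2\theta_\nu=\tfrac12G\sin\theta\ \text{ on }\Gamma. \tag{4.3}$$

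Since $\theta=0$ on the bed, $|\theta|\le CD\varepsilon$. Using also that $b=1$ somewhere on $\Gamma$, we get
$$|\Delta\theta|\le CD^{-3}\varepsilon\ \text{ in }\Omega,\qquad |b_s|\le CD^{-3}\varepsilon,\quad|q-b|+|b-1|\le C\varepsilon\ \text{ on }\Gamma. \tag{4.4}$$
By (4.3), $|\theta_{ss}|\le C\varepsilon$ on $\Gamma$. Local Dirichlet estimates, applied to $\theta$ minus a constant, give $\|\nabla\theta\|_{C^\alpha}\le C\varepsilon$. Using (4.3) once more,
$$\|\nabla\theta\|_{C^{1,\alpha}}\le C\varepsilon. \tag{4.5}$$

*Step 2: decay.* We claim that
$$|\nabla\theta|\le\frac{C\varepsilon}{1+\psi}. \tag{4.6}$$
Let $T$ be the periodic harmonic function with $T=\log q$ on $\Gamma$ and $T_y=0$ on the bed. By (4.4), $|T|\le C\varepsilon$. Choose $\Theta$ so that $T-i\Theta$ is holomorphic and $\Theta=0$ on the bed.

The periodic function $R=\theta-\Theta$ vanishes on the bed. By (4.2), $R_\nu=0$ on $\Gamma$. Since $\Delta(D^2-\psi^2)\le-1/C$ for large $D$, comparison gives
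$$|R|\le CD^{-3}\varepsilon(D^2-\psi^2)\le C\varepsilon/D .$$
Reflect $T$ and $R$ across the bed, and apply interior gradient estimates on a disc of radius $r=\operatorname{dist}(\cdot,\Gamma)\le CD$. We get
$$|\nabla\theta|\le C\varepsilon/r+CrD^{-3}\varepsilon\le C\varepsilon/r,$$
which proves (4.6).

*Step 3: an almost conserved quantity.* Put
$$S=\nabla\theta\otimes\nabla\theta-\tfrac12|\nabla\theta|^2I,\qquad J=S\mathbf t/q .$$
By (4.2), in the frame $(\mathbf t,\boldsymbol\nu)$ the matrix $\nabla(\mathbf t/q)$ has equal diagonal entries, and its off-diagonal entries sum to $f/q^2$. The matrix $S$ is symmetric and trace-free, and $\operatorname{div}S=\Delta\theta\,\nabla\theta$. Hence
$$\operatorname{div}J=\frac{3f\theta_s\theta_\nu+f_y\theta_s\sin\theta}{q^2}.$$
On $\Gamma$, (4.1) and (4.2) give
$$J\cdot\boldsymbol\nu=\frac{\theta_s\theta_\nu}q=-\partial_s\frac{(q-b)^2}{2q}-\frac{q-b}{q}\,b_s .$$
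Let $\ell_s$ be the gradient line starting at the point $s$ of $\Gamma$. Define
$$\mathcal E(s)=\frac{(q-b)^2}{2q}(s)+\int_{\ell_s}\frac{\theta_\nu^2-\theta_s^2}{2q}\,d\ell .$$
Apply the divergence theorem between two gradient lines. With integrals taken over one period, it gives
$$\operatorname{osc}\mathcal E\le\iint|\operatorname{div}J|+C\int_\Gamma|q-b||b_s|\,ds\le\frac{C\varepsilon^2}{D}. \tag{4.7}$$
For the last inequality, (4.6) and the coarea formula give $\iint|\nabla\theta|^2\le C\varepsilon^2D^2$. Also $\iint|\theta||\nabla\theta|\le C\varepsilon^2D^4$, and (4.4) bounds the boundary term.

*Step 4: limits.* Take any sequence of nonlaminar flows with $D\to\infty$, and any base points on their surfaces.

Let $\psi^0$ be the periodic harmonic function with the same boundary values as $\psi$. Comparison gives
$$|\psi-\psi^0|\le CD^{-3}\psi(D-\psi)\le C/D .$$
By Schauder estimates, $\|\psi-\psi^0\|_{C^{3,\alpha}}\le C/D$. Let $\zeta$ be the conformal map of $\Omega$ onto a strip that has $\operatorname{Im}\zeta=-\psi^0$ and sends the base point to $0$. Then
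$$\zeta'=qe^{-i\theta}+O(1/D)\quad\text{in }C^{2,\alpha}. \tag{4.8}$$

We use $\zeta$ as the coordinate. The gradient line from the base point converges locally to the negative imaginary axis. By (4.6), dominated convergence applies to the integral in $\mathcal E/\varepsilon^2$. We show that, along a subsequence, one of the following holds, with $\mathcal E$ evaluated at the base point.

* (A) $\mathcal E/\varepsilon^2\to0$, and $\nabla\theta/\varepsilon\to0$ locally uniformly.
* (B) $\mathcal E/\varepsilon^2$ has a positive limit, and $\kappa/\varepsilon$ converges in $C^1_{\rm loc}$ to a sign-changing function with only simple zeros.

Suppose first that $\varepsilon$ has a positive limit. By (4.8), a subsequence of $\log q-i\theta$ converges in $C^2_{\rm loc}$ to a bounded holomorphic function $\tau-i\theta$ in the lower half-plane. By (4.1), the derivative of $\theta$ along the real axis is $(q^2-1)/(2q)=\sinh\tau$.

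After reflection to the upper half-plane, Theorem 3 applies. In the notation of Section 2, (2.1) gives
$$\lim\mathcal E=U(0,0)-2+\int_0^\infty U_y(0,y)\,dy=\lim_{y\to\infty}U(0,y)-2 .$$
This is the mean of $\cosh\tau-1$ on the axis. If $r=0$, we have (A). If $r>0$, the limit curvature $(e^{2\tau}-1)/2$ is a positive function times $\cos k(x-x_0)$, and we have (B).

Suppose next that $\varepsilon\to0$. By (4.2), (4.4) and (4.8), $\zeta'$ tends locally to a unimodular constant along a subsequence. Write $\zeta=x+iy$. By (4.3)–(4.5), a subsequence of $(\theta-\theta(0))/\varepsilon$ converges in $C^2_{\rm loc}$ to a harmonic function $\vartheta$ with
$$\vartheta_{xx}+\vartheta_y=0\quad\text{on }y=0 .$$
The bounded harmonic function $\vartheta_y-\vartheta_{yy}$ vanishes on the axis, hence everywhere. Together with (4.6), this forces
$$\vartheta=ae^y\sin(x+x_0)+\text{const}.$$
On the axis, both $\kappa/\varepsilon$ and $(q-b)/\varepsilon$ converge to $a\cos(x+x_0)$. Therefore
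$$\mathcal E/\varepsilon^2\to\tfrac12a^2\cos^2x_0+\tfrac14a^2(\sin^2x_0-\cos^2x_0)=\tfrac14a^2 .$$
We have (A) if $a=0$, and (B) otherwise.

*Step 5: conclusion.* Since $\Gamma$ has length $\asymp\mu$ per period, it suffices to show that the zeros of $\kappa$ are simple and have gaps $\asymp1$. If this fails, there is a sequence with $D\to\infty$ having multiple zeros, or pairs of zeros at distance tending to $0$, or zero-free arcs of length tending to $\infty$.

First put the base point on the gradient line through a point where $|\nabla\theta|=\varepsilon$. By (4.6), $\psi\le C$ at that point, so (A) is impossible. Thus (B) holds along a subsequence. By (4.7), $\min_s\mathcal E/\varepsilon^2$ then has a positive limit.

Now put the base point at the offending zero, or at the midpoint of the offending arc. Again (A) is impossible, and (B) gives a contradiction. ∎

## 5. Laminar flows and degree

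### A fixed point formulation

We gain compactness by inverting the curvature term, as in [2, 7, 15]. Let $X$ be the space of even, $L$-periodic functions in $C^{2,\alpha}(\mathbb R\times[-m,0])$ that vanish at $p=-m$. Let $X_n$ be its subspace of $L/n$-periodic functions.

Write $\langle\cdot\rangle$ for the mean in $x$, put $d=\langle h(\cdot,0)\rangle$, and define
$$\mathcal L_hw=(1+h_x^2)w_{pp}-2h_xh_pw_{xp}+h_p^2w_{xx},\qquad
\mathcal B=\frac{1+h_x^2}{h_p^2}+2g\rho_0(h-d)-\mu .$$
Waves correspond to the zeros with $h_p>0$ of
$$\mathcal G(\mu,h)=\Big(\mathcal L_hh-h_p^3f(-p,h-d),\ \ \big[-h_{xx}+\tfrac1{2\sigma}(1+h_x^2)^{3/2}\mathcal B\big]_{p=0}\Big);$$
see [16, §2].

The operator $P_hw=(\mathcal L_hw,[w-w_{xx}]_{p=0})$ is an isomorphism from $X$ onto the even periodic pairs in $C^\alpha\times C^\alpha$. To invert it, solve the boundary equation and then a Dirichlet problem. The same holds with one more derivative.

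The expression $P_hh-\mathcal G$ contains no second derivatives. Hence
$$K(\mu,h)=h-P_h^{-1}\mathcal G(\mu,h)$$
is real analytic from $\{h_p>0\}\subset\mathbb R\times X$ into $X\cap C^{3,\alpha}$. In particular it is locally compact as a map into $X$. It preserves each $X_n$, and its fixed points are exactly the waves.

### Linearization

For a laminar flow $h=H(p)$ with $\mu=\lambda$, the functions $a=1/H'$ and $Y=H-d$ solve
$$Y'=1/a,\qquad(a^2)'=-2f(-p,Y),\qquad Y(0)=0,\quad a(0)^2=\lambda .$$
So the laminar flows form a smooth family $H_\lambda$, indexed by an open set $\Lambda\subset(0,\infty)$. All large $\lambda$ lie in $\Lambda$, with $a^2=\lambda+O(1)$.

The linearization at $H_\lambda$ splits into Fourier modes. Mode $0$ has no kernel. Indeed, if $w$ is in that kernel, then $Z=w-w(0)$ solves $(a^3Z')'=g\rho'Z$ with $Z(0)=Z'(0)=0$, and $w(-m)=0$.

For $n\ge1$ and $k=k_n$, the function $w(p)\cos kx$ is in the kernel exactly when
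$$(a^3w')'=(k^2a+g\rho')w,\qquad w(-m)=0,\qquad(a^3w')(0)=(g\rho_0+\sigma k^2)w(0). \tag{5.1}$$
Call $\lambda$ *$n$-critical* if (5.1) has a nonzero solution. By the implicit function theorem, every laminar flow in $\mathcal N$ is critical for some $n$. Put
$$\mathcal Q(w)=\int_{-m}^0\big(a^3w'^2+(k^2a+g\rho')w^2\big)dp,$$
$$\mathcal D(k,\lambda)=\inf\{\mathcal Q(w):w(-m)=0,\ w(0)=1\}-g\rho_0-\sigma k^2 .$$

**Lemma 8.** *The fast flows correspond to a half-line $(\lambda_\sharp,\infty)$. Let $I$ be this half-line or, under the convexity hypothesis of Theorem 1(c), let $I=\Lambda$.*

1. *A value $\lambda\in I$ is $n$-critical exactly when $\mathcal D(k_n,\lambda)=0$.*
2. *The function $\mathcal D(k,\cdot)$ has at most one zero in $I$, and $\partial_\lambda\mathcal D>0$ there.*
3. *A compact subset of $I$ contains $n$-critical values for only finitely many $n$.*
4. *The value $\lambda_n$ exists for large $n$ and tends to infinity. A large $\lambda$ is $n$-critical for at most one $n$.*

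*Proof.* Consider a fast flow. By Poincaré's inequality, the form $\int(a^3w'^2+g\rho'w^2)$ is coercive on any subinterval, for functions vanishing at one end. So the infimum in $\mathcal D$ is attained by the unique solution of the differential equation in (5.1) with $w(-m)=0$ and $w(0)=1$. It equals $(a^3w')(0)$. This gives 1.

Let a dot denote $\partial_\lambda$. The function $Z=\dot Y$ satisfies
$$(a^3Z')'=g\rho'Z,\qquad Z(0)=0,\qquad a^3Z'=-a\dot a,\qquad(a^3Z')(0)=-\tfrac12 .$$
If $Z'(p_1)=0$, integration by parts on $[p_1,0]$ contradicts coercivity. Thus $\dot a>0$. The open set of fast parameters is therefore a half-line. At the minimizer,
$$\partial_\lambda\mathcal D=\int\dot a\,(3a^2w'^2+k^2w^2)\,dp>0,$$
which gives 2.

Now assume the convexity hypothesis, and let $\Psi(y)$ be the laminar stream function. Substitute $\phi=aw$ and $dp=a\,dy$, and use $a_{yy}=f_\psi a-g\rho'$. This gives
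$$\mathcal Q(w)=\int_{-d}^0\big(\phi_y^2+(k^2+f_\psi(\Psi,y))\phi^2\big)dy-\sqrt\lambda\,\beta(0)w(0)^2 .$$
For $y\le0$, $f_\psi$ is nonnegative and nondecreasing in $\psi$. So $\mathcal Q$ is coercive when $w(0)=0$, and 1 follows as before.

Let $\mathcal M>0$ be the minimum of the last integral over $\phi(-d)=0$, $\phi(0)=1$. By ODE comparison, $\Psi$ increases and $d$ decreases as $\lambda$ increases in $\Lambda$. Hence $\mathcal M$ is nondecreasing on $\Lambda$. Statement 2 follows from
$$\mathcal D/\sqrt\lambda=\sqrt\lambda\,\mathcal M-\beta(0)-(g\rho_0+\sigma k^2)/\sqrt\lambda .$$

The test function $(1+(k+1/m)p)_+$ gives
$$\mathcal D(k,\lambda)\le C(1+k)-\sigma k^2, \tag{5.2}$$
with $C$ locally uniform in $\lambda$ and independent of $\sigma$. Also $\mathcal D(k,\lambda)\to\infty$ as $\lambda\to\infty$. These facts give 3 and the first part of 4.

Finally, $\mathcal D$ is concave in $k^2$, being an infimum of affine functions. For large $\lambda$ it is positive at $k=0$, so it has at most one positive zero. ∎

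The next proof combines Rabinowitz's argument [13] with restriction to the most symmetric mode, a familiar device in equivariant bifurcation theory.

**Proposition 9.** *Every critical flow with $\lambda\in I$ lies in $\mathcal N$. A bifurcating continuum all of whose laminar flows have $\lambda\in I$ is not compact.*

*Proof.* Let $\lambda_*\in I$ be critical, and let $n$ be its largest critical mode. The kernel in $X_n$ is one-dimensional. If $w_\lambda$ is the minimizer defining $\mathcal D(k_n,\lambda)$, then
$$\mathcal G_h(\lambda,H_\lambda)[w_\lambda\cos k_nx]=\sigma^{-1}\mathcal D(k_n,\lambda)\,(0,-\cos k_nx).$$
At $\lambda_*$ the pair $(0,\cos k_nx)$ is not in the range. This is because every solution of the interior equation in (5.1) that vanishes at $-m$ is a multiple of $w_{\lambda_*}$.

Differentiating in $\lambda$ and using $\partial_\lambda\mathcal D\ne0$ gives the Crandall–Rabinowitz transversality condition. At a transversal crossing with one-dimensional kernel, nontrivial solutions bifurcate and the Leray–Schauder index of the trivial solution changes sign [9, Chapters I–II]. This proves the first claim.

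Now suppose that $\mathcal C$ is a compact continuum as in the statement. By Lemma 8(3), there is a largest $n$ for which $\mathcal C$ contains an $n$-critical flow. Call this flow $z_*=(\lambda_*,H_{\lambda_*})$.

Let $\mathcal N'$ be the closure of the nonlaminar waves in $\mathbb R\times X_n$. Let $\mathcal C'\subset\mathcal C$ be its component through $z_*$. Any laminar flow in $\mathcal C'$ is critical for a multiple of $n$. By maximality it is $n$-critical, and by Lemma 8(2) it is $z_*$.

Critical values are isolated in $I$, so the other laminar flows in $\mathcal N'$ form a closed set disjoint from $\mathcal C'$. A compact component of a locally compact space has arbitrarily small compact open neighbourhoods. So there is a compact, relatively open set $\mathcal K\subset\mathcal N'$ whose only laminar flow is $z_*$.

For $\mu\ne\lambda_*$, the slice $\mathcal K_\mu$ is an isolated compact set of fixed points of $K(\mu,\cdot)$ in $X_n$. By homotopy invariance, its index is constant on each side of $\lambda_*$. It is empty for large $|\mu|$, so this index is zero.

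For $\mu$ near $\lambda_*$, homotopy invariance also shows that the index of $\mathcal K_\mu\cup\{H_\mu\}$ is constant. Thus $H_\mu$ has the same index on both sides of $\lambda_*$, a contradiction. ∎

## 6. Proof of Theorem 1

**Lemma 10.** *Given $M$, there are $\mu_0>\lambda_\sharp$, $C_1\ge1$ and a locally constant function $N$ on*
$$\mathcal N^*=\{(\mu,h)\in\mathcal N:\max h\le M,\ \mu\ge\mu_0\}$$
*such that $\mu/C_1\le N\le C_1\mu$, and $N=2n$ at an $n$-critical laminar flow.*

*Proof.* Apply Proposition 7 with $M+1$. At a nonlaminar wave let $N$ count the zeros of $\kappa$ per period. They are simple, and $\kappa\in C^1$ depends continuously on the wave because $h=K(\mu,h)$. So $N$ is locally constant there.

For large $\mu_0$, a laminar flow in $\mathcal N^*$ is $n$-critical for exactly one $n$, by Lemma 8(4). Let nonlaminar waves $(\mu_j,h_j)$ converge to it. Since $K$ is smooth into $C^{3,\alpha}$, a subsequence of $(h_j-H_{\mu_j})/\|h_j-H_{\mu_j}\|_X$ converges in $C^{3,\alpha}$ to a nonzero kernel element. Its trace is a nonzero multiple of $\cos k_nx$. So $N=2n$ for all nearby nonlaminar waves, and the bounds pass to the limit. ∎

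**Proof of (a).** Let $\mathcal C\subset\mathcal N$ be connected, with $\max h\le M$ on it. Choose $\mu_1\ge\mu_0$ so that some point of $\mathcal C$ has $\mu<\mu_1$. The set
$$\{z\in\mathcal C:\mu\ge\mu_1,\ N>C_1\mu_1\}$$
is closed in $\mathcal C$. It is also open, since $\mu>\mu_1$ on it. It is not all of $\mathcal C$, so it is empty. Hence $\mu\le C_1^2\mu_1$ on $\mathcal C$. Proposition 6 now bounds $q$, and (1.2) bounds $\kappa$.

Suppose that a continuum does not reach stagnation. Then $h_p=-1/\psi_y$ is bounded on it, and hence so is $h$. The bounds just proved and Lemma 4 show that $h$ is bounded in $C^{3,\alpha}$ and that $h_p\ge1/C$. So the continuum is compact.

Finally, analytic Lyapunov–Schmidt reduction identifies the set of waves locally with a finite-dimensional real analytic set. The laminar waves are cut out by the analytic equation $\iint h_x^2=0$. Thus $\mathcal N$ is locally semianalytic. Semianalytic sets are triangulable [11], hence locally path-connected. So the components of $\mathcal N$ are path-connected.

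**Proof of (b) and (c).** Combine (a) with Proposition 9.

**Proof of (e).** Take $M=1$. By Proposition 6, following gradient lines gives $\max h\le C\mu^{-1/2}$ on $\mathcal N^*$. Enlarge $\mu_0$ so that this is less than $1$.

If $2n>C_1\mu_0$, the set $\{z\in\mathcal N^*:N=2n\}$ is then open and closed in $\mathcal N$. For large $n$ it contains $(\lambda_n,H_{\lambda_n})$, and hence $\mathcal C_n$. By Lemma 8(2), it contains no other laminar flow. Now apply (a) and (b).

**Proof of (d).** We claim that there is $\mu_1>\lambda_\sharp$ such that, for large $\sigma$, the only wave with $\mu=\mu_1$ is $H_{\mu_1}$.

This suffices. By (5.2), for large $\sigma$ we have $\mathcal D(k_n,\mu_1)<0$ for all $n$. So every $\lambda_n$ exists and exceeds $\mu_1$, and $\mathcal N$ has no point with $\mu=\mu_1$. All laminar flows in $\mathcal C_n$ are therefore fast, and (a) and (b) apply.

To prove the claim, fix $d_0\in(0,1)$ with $\sup_{|y|\le1}|f_\psi|<\pi^2/d_0^2$. Consider any sequence of waves with $\mu=\mu_1$ and $\sigma\to\infty$.

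*The surface flattens.* Since $\kappa=\partial_x\sin\theta$ has mean zero, $\langle q^2\rangle=\mu_1$ on $\Gamma$. By (3.1), $2\sigma\kappa=q^2-(\mu_1-2g\rho_0\eta)$ is a difference of nonnegative functions of mean $\mu_1$. Thus $\langle|\kappa|\rangle\le\mu_1/\sigma$, and $\eta\to0$ in $C^1$.

*Depth bounds.* The field $\mathbf V=\psi_y\nabla\psi-\frac12q^2(0,1)$ has divergence $f\psi_y$. Its upward flux through one period of a streamline is $\frac12\int q^2dx$.

Suppose $d\ge d_0$. Apply the divergence theorem to $\chi(y)\mathbf V$, where $\chi=1$ for $y\ge-d_0/3$ and $\chi=0$ for $y\le-2d_0/3$. Since $0\le\psi\le m$, interior estimates bound $q$ on the support of $\chi'$. Also $\int|\psi_y|\,dy=m$. We obtain $\mu_1\le C$, with $C$ independent of $\mu_1$.

Fix $\mu_1>\max(C,\lambda_\sharp)$. Then eventually $d<d_0$. The same identity without the cutoff gives $\langle h_p^{-2}\rangle\le\mu_1+C$ on each streamline. By Jensen's inequality, $d\ge m(\mu_1+C)^{-1/2}$.

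*Convergence.* If $\kappa$ were unbounded, then $A^2/\sigma\to\infty$ along a subsequence. Rescale with speed $A$, so that the bed recedes to infinity. The first parts of Lemmas 4 and 5 give $\kappa\ge1/4$ on an arc of fixed length. This contradicts $\eta'\to0$.

So $\kappa$ is bounded. Dirichlet estimates then bound $q$, and Lemma 4 applies in full. Any limit $\psi$ solves (1.1) in a flat strip of depth at most $d_0$. Its derivative $\psi_x$ solves $\Delta\psi_x=f_\psi\psi_x$ with zero boundary values, so it vanishes by the choice of $d_0$. Since $q^2=\mu_1$ on the surface, ODE uniqueness shows that $h\to H_{\mu_1}$ in $X$.

*Local uniqueness.* With $t=1/(2\sigma)$, the surface condition is equivalent to
$$\kappa=t(\mathcal B-\langle\mathcal B\rangle)+\langle\mathcal B\rangle .$$
At $t=0$, the linearization of this form of the problem at $H_{\mu_1}$ is a compact perturbation of an isomorphism. Mode $0$ has no kernel, as before. In a mode $n\ge1$, a kernel element has $w(0)=0$, so it vanishes by coercivity. The implicit function theorem shows that eventually $h=H_{\mu_1}$. This proves the claim. ∎

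## 7. Proof of Theorem 2

Here $f\equiv0$, so we may take $M=\infty$. We have
$$\mathcal D(k,\lambda)=\lambda k\coth(km/\sqrt\lambda)-g\rho_0-\sigma k^2 .$$
Thus every $\lambda_n$ exists. Since $\coth t\le1+1/t$, we also have $\inf_n\lambda_n>0$.

**The conformal formulation.** Let $\delta>0$, and let $\theta\in C^{1,\alpha}$ be odd and $L$-periodic. There is a unique holomorphic function $Z$ on the strip $-\delta<\operatorname{Im}\xi<0$ such that:

* $Z'\neq0$, with $\arg Z'=\theta$ on the top and $\arg Z'=0$ on the bottom;
* $Z(\xi+L)=Z(\xi)+L$ and $\operatorname{Re}Z(0)=0$;
* $\int\operatorname{Im}Z\,d(\operatorname{Re}Z)=0$ over a period of the top.

Let $\mathcal U$ be the open set of $(\delta,\theta)$ for which $Z$ is injective on the closed strip. On $\mathcal U$, the function $\psi=-(m/\delta)\operatorname{Im}Z^{-1}$ solves (1.1), and (1.2) becomes
$$\theta'=\frac{|Z'|}{2\sigma}\Big(\frac{m^2}{\delta^2|Z'|^2}+2g\rho_0\operatorname{Im}Z-\mu\Big).$$
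Choose $\mu$ so that the right side has mean zero, and let $\widetilde K(\delta,\theta)$ be its odd primitive. Then $\widetilde K$ is smooth into $C^{2,\alpha}$, preserves $L/n$-periodicity, and vanishes at $\theta=0$. The operator $I-\widetilde K_\theta(\delta,0)$ multiplies $\sin k\xi$ by $-\mathcal D(k,m^2/\delta^2)/(\sigma k^2)$.

Let $\widetilde{\mathcal C}_n$ be the component through $(m/\sqrt{\lambda_n},0)$ of the closure in $\mathcal U$ of the nonzero fixed points. The proof of Proposition 9, with $\delta$ as the parameter, shows that $\widetilde{\mathcal C}_n$ is not compact.

Every pair with $|\theta|\le\pi/2$ lies in $\mathcal U$. Indeed, $\operatorname{Re}Z'>0$ below the top of the convex strip, and the top curve is simple. Fixed points with $|\theta|\le\pi/2$ are flows in the sense of Section 3.

**Bounds.** Let $\mathcal C$ be either $\mathcal C_n$, or $\widetilde{\mathcal C}_n$ under the assumption that $|\theta|\le\pi/2$ on all of it. The proof of Lemma 10 applies to $\widetilde K$, with the zeros of $\theta'$ as the zeros of $\kappa$. As in Theorem 1(a), $\mu$ and $A$ are bounded on $\mathcal C$.

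By Lemma 5 and (1.2), $y$ and $\kappa$ are bounded on $\Gamma$. The bed is at distance at least $m/A$, so Lemma 4 gives a collar of fixed width. Its area is bounded, and hence so is the length of $\Gamma$ per period.

Harnack's inequality, Hopf's lemma and the boundary gradient estimate now give $\max_\Gamma q\le C\min_\Gamma q$. The function $\log q$ is harmonic with zero normal derivative on the bed, so $q\asymp A$ in $\Omega$.

We next bound $A$ from below. For the laminar flows in $\mathcal C$ this follows from $\inf\lambda_n>0$. For the others, the unscaled form of (4.3) and $\operatorname{div}(q^2\nabla\theta)=0$ give
$$\int_\Gamma(\sigma\theta_s^2+g\rho_0\theta\sin\theta)\,ds=\iint q^2|\nabla\theta|^2\le CA^2\int_\Gamma(\theta_s^2+\theta^2)\,ds .$$
The inequality is Dirichlet's principle, comparing the harmonic function $\theta$ with an extension supported in the collar. Since $\theta\sin\theta\ge2\theta^2/\pi$, we get $A\ge1/C$. Thus $q\asymp1$ on $\mathcal C$, and following gradient lines bounds the depth.

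**Conclusion.** By Theorem 1(c), the infimum of $q\cos\theta$ on $\mathcal C_n$ is zero. Since $q\asymp1$, we have $\sup|\theta|=\pi/2$. The harmonic function $\theta$ takes its extreme values on $\Gamma$, so $|\eta'|$ is unbounded on $\mathcal C_n$.

Finally, suppose that $|\theta|\le\pi/2$ on all of $\widetilde{\mathcal C}_n$. Then $\delta=mL/\int_\Gamma q\,ds$ stays in a compact subset of $(0,\infty)$. Since $d\xi=(\delta q/m)\,ds$, Lemma 4 bounds $\theta$ in $C^{2,\alpha}$. All limit points satisfy $|\theta|\le\pi/2$ and so lie in $\mathcal U$. This makes $\widetilde{\mathcal C}_n$ compact, a contradiction.

Hence $\widetilde{\mathcal C}_n$ contains a solution with $\max|\theta|>\pi/2$. This is an overhanging wave without self-intersections. ∎

## References

1. B. Akers, D. Ambrose, J. D. Wright, Gravity perturbed Crapper waves, *Proc. R. Soc. A* 470 (2014), 20130526.
2. D. Ambrose, W. Strauss, J. D. Wright, Global bifurcation theory for periodic traveling interfacial gravity–capillary waves, *Ann. Inst. H. Poincaré C* 33 (2016), 1081–1101.
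3. C. Amick, J. Toland, Uniqueness and related analytic properties for the Benjamin–Ono equation, *Acta Math.* 167 (1991), 107–126.
4. A. Constantin, W. Strauss, Exact steady periodic water waves with vorticity, *Comm. Pure Appl. Math.* 57 (2004), 481–527.
5. G. Crapper, An exact solution for progressive capillary waves of arbitrary amplitude, *J. Fluid Mech.* 2 (1957), 532–540.
6. F. Hamel, N. Nadirashvili, Shear flows of an ideal fluid and elliptic equations in unbounded domains, *Comm. Pure Appl. Math.* 70 (2017), 590–608.
7. D. Henry, A.-V. Matioc, Global bifurcation of capillary–gravity-stratified water waves, *Proc. Roy. Soc. Edinburgh A* 144 (2014), 775–786.
8. B. Hilder, G. To, E. Wahlén, Global bifurcation of doubly periodic gravity-capillary waves on Beltrami flows, arXiv:2607.03282.
9. H. Kielhöfer, *Bifurcation Theory*, 2nd ed., Springer, 2012.
10. W. Kinnersley, Exact large amplitude capillary waves on sheets of fluid, *J. Fluid Mech.* 77 (1976), 229–241.
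11. S. Łojasiewicz, Triangulation of semi-analytic sets, *Ann. Scuola Norm. Sup. Pisa* 18 (1964), 449–474.
12. H. Okamoto, Uniqueness of Crapper's pure capillary waves of permanent shape, *J. Math. Sci. Univ. Tokyo* 12 (2005), 67–75.
13. P. Rabinowitz, Some global results for nonlinear eigenvalue problems, *J. Funct. Anal.* 7 (1971), 487–513.
14. J. Toland, The Peierls–Nabarro and Benjamin–Ono equations, *J. Funct. Anal.* 145 (1997), 136–150.
15. E. Wahlén, J. Weber, Global bifurcation of capillary-gravity water waves with overhanging profiles and arbitrary vorticity, arXiv:2109.06070.
16. S. Walsh, Steady periodic gravity waves with surface tension, arXiv:0911.1375. See also *Discrete Contin. Dyn. Syst.* 34 (2014), 3241–3285 and 3287–3315.
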